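\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Best}{\mathrm{Best}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\done}{\textsc{done}}
\newcommand{\overflow}{\textsc{overflow}}

\title{A Pseudopolynomial Time Algorithm for Knapsack\\ in Nearly Square-Root Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the space needed by pseudo-polynomial time algorithms. Bellman's algorithm for Knapsack with $n$ items and capacity $W$ keeps a table of $W+1$ numbers. Algebraic methods remove this table for Subset Sum, but for Knapsack they take time exponential in the bit length of the profits. We show that, for every fixed $\eta>0$, Knapsack can be solved deterministically in time polynomial in $n$, $W$ and the bit length of the profits while storing only about $W^{1/2+\eta}$ numbers. When $n=W^{o(1)}$, expected time $W^{1+\delta}$ is possible with space $W^{1-\Omega(\delta^2)}$. In the same regime, the answers for all targets of a Knapsack or Subset Sum instance can be stored in space $W^{1-\Omega(\delta^2)}$ and retrieved in time $W^{\delta}$.
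\end{abstract}

\section{Introduction}

An instance of Knapsack consists of a capacity $W$ and $n$ items, each with a non-negative integer weight and profit. The task is to find a most profitable set of items of total weight at most $W$. Subset Sum has no profits and asks for a set of weight exactly $W$. Bellman's dynamic program~\cite{Bel57} solves both problems with $O(nW)$ arithmetic operations on a table of $W+1$ entries. This raises two basic questions: how far can the time be reduced, and is the table needed?

For Subset Sum, both questions now have strong answers. Bringmann~\cite{Bri17} reduced the time to $\widetilde O(n+W)$.\footnote{We write $\widetilde O(T)$ for $T\log^{O(1)}T$.} Chen, Lian, Mao and Zhang~\cite{CLMZ24} reached $\widetilde O(n+\sqrt{w_{\max}W})$, where $w_{\max}$ is the largest weight, as a step towards time near-linear in $n+w_{\max}$. That goal has since been met up to a subpolynomial factor by Chen, Mao and Zhang~\cite{CMZ26} and by Jin and Mao~\cite{JM26}. As for space, Lokshtanov and Nederlof~\cite{LN10} showed that pseudo-polynomial time is possible in polynomial space. Even polylogarithmic space suffices~\cite{EJT10,Kan10,JVW21}.

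For Knapsack, much less is known about space. The algorithms just mentioned save space by extracting a coefficient of a generating function. Profits have to enter that function as exponents, so the running time becomes polynomial in their \emph{values}~\cite{LN10}. Bellman's algorithm is polynomial in their \emph{bit length} $L$. The general tools for saving space do not close this gap. Savitch's recursion~\cite{Sav70} uses polynomial space but takes $W^{O(\log n)}$ time. The best polynomial-time algorithm for directed reachability on $M$ vertices saves only a factor of $2^{\Theta(\sqrt{\log M})}$ in space~\cite{BBRS98}. To our knowledge, no algorithm for Knapsack was known that runs in $\poly(n,W,L)$ time and $W^{1-\Omega(1)}\poly(n,L)$ space.

\subsection{Our Results}

We give such an algorithm. Space always means working memory: the input is read-only and the output is write-only.

\begin{theorem}\label{thm:main}
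For every fixed $\eta\in(0,1/2)$, Knapsack can be solved deterministically in time $n^{O(1/\eta^3)}W^{O(1/\eta)}L^{O(1)}$ using $O(W^{1/2+\eta}(L+\log n)\log n)$ bits of space.
\end{theorem}

A polynomial saving in space is also possible at almost no cost in the exponent of $W$. In the next two theorems, the exponent of $n$ depends on $\delta$, so they are of most interest when $n=W^{o(1)}$.

\begin{theorem}\label{thm:fast}
For every fixed $\delta\in(0,1)$ there is $\beta=\Omega(\delta^2)$ such that a zero-error randomized algorithm solves Knapsack in expected time $O(W^{1+\delta}+n^{O(1)})\cdot L^{O(1)}$ using $O(W^{1-\beta}(L+\log n)\log n)$ bits of space.
\end{theorem}

The table is also useful because it answers a query for any target. It can be compressed for this purpose too. We are not aware of an earlier result of this kind, even for Subset Sum.

\begin{theorem}\label{thm:oracle}
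For every fixed $\delta\in(0,1)$ there is $\beta=\Omega(\delta^2)$ such that the following holds. In randomized $\poly(n,W,L)$ time we can build a data structure of $O((W^{1-\beta}+n^{O(1)})L)$ bits. Given any $r\le W$, it returns in time $O(W^{\delta})\cdot\poly(L,\log n)$ the largest profit of a set of weight exactly $r$, or reports that no such set exists.
\end{theorem}

The method applies to dynamic programs whose states consist of a vertex and an additive counter. Here are two further consequences, where $L$ bounds the bit length of all input numbers.

\begin{corollary}\label{cor:more}
Fix $\eta\in(0,1/2)$. The following problems have deterministic algorithms.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item Constrained Shortest Path: in an $n$-vertex digraph with non-negative integer weights and costs, find a cheapest path of weight at most $W$ between two given vertices. The time is $\poly(n,W,L)$ and the space is $W^{1/2+\eta}\poly(n,L)$.
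\item Find a $(1-\varepsilon)$-approximate solution to Knapsack. The time is $\poly(n,1/\varepsilon,L)$ and the space is $(n/\varepsilon)^{1/2+\eta}\poly(L,\log n)$.
\end{enumerate}
\end{corollary}

These results stop short of polynomial space for Knapsack, and they do not improve any running time when space is unrestricted.

\subsection{Technical Overview}

View a partial solution as a path that decides the items one at a time. Bellman's table has one job: when several paths reach the same item with the same weight, it discards all but the best. Without it, the number of paths grows exponentially. We replace this exact test by a weak one that needs little memory, and show that the weak test still keeps the search polynomial.

\paragraph{Storing only heavy prefixes.}
We use a hierarchy of $J$ procedures, for a constant $J$. Each runs Bellman's algorithm from a given prefix, with one change. It first offers every path in its table to the procedure one level below. If that procedure manages to explore all optimal continuations of the path, the path is dropped. Otherwise the path is \emph{heavy} and stays in the table. A procedure gives up when it has more than $B$ heavy paths at once. Thus the whole hierarchy stores $O(JB)$ paths. We must show that the top procedure never gives up.

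\paragraph{Pruning with sampled suffixes.}
We sample about $W/K$ weights. For every interval of items and every sampled weight, we store the best solution of that weight within that interval. Let $U$ be the current table of some procedure. A path explored further down is rejected if a member of $U$ followed by a stored suffix has the same weight and is better.

Fix an end point and a total weight $v$, and rank the members of $U$ by their best completion to weight $v$. The first $K$ of them have different weights, so they need suffixes of $K$ different weights. One of these is likely to be sampled, and then every continuation of a lower-ranked member is rejected. Hence, however large $U$ is, at most $K$ of its members have a surviving continuation of weight $v$. This is the sampling argument that bounds the size of bunches in the distance oracle of Thorup and Zwick~\cite{TZ05}. It is useful here because one stored suffix can be attached to a prefix of any weight. In an arbitrary dynamic program of width $W$, we would have to sample from $W^2$ pairs of states.

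\paragraph{Combining the two ideas.}
Suppose that a procedure of some level can give up only if its surviving paths reach at least $f$ different states. If the procedure above it gives up, then $B$ heavy paths each lead to $f$ states, and each state is shared by at most $K$ of them. Together they reach $fB/K$ states. With $B\approx KW^{1/J}$, a failure of the top procedure would therefore exhibit more states than exist. The space is about $W/K+KW^{1/J}$. Taking $K\approx\sqrt W$ gives Theorem~\ref{thm:main}, and taking $K\approx W^{1/J^2}$ gives Theorem~\ref{thm:fast}. The stored suffixes are computed by the same search, working from the last item to the first.

\subsection{Further Related Works}

Without a restriction on space, Knapsack can be solved in time $\widetilde O(n+w_{\max}^2)$~\cite{Bri24,Jin24}, and truly subquadratic algorithms have appeared recently~\cite{AV26,Zho26}. Classical storage reductions recover an optimal solution from a constant number of rows of the table, but do not shorten the rows; see~\cite{KPP04}. Trade-offs between time and space are known for dynamic programs over subsets~\cite{KP10}. For longest common subsequence, a polynomial-time algorithm with a subpolynomial saving in space is given in~\cite{KHO21}.

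Theorem~\ref{thm:oracle} uses the function inversion scheme of Fiat and Naor~\cite{FN99}. Its use for indexing sums is due to Golovnev et al.~\cite{GGH20} and to Kopelowitz and Porat~\cite{KP19}. Applied directly to Subset Sum, it would have to invert a function on $2^n$ points. Our search replaces this domain by one of size $W^{1+O(\delta)}$. The inversion scheme is the only outside theorem that our proofs use.

\subsection{Paper Outline}

Section~\ref{sec:pre} formulates a path problem that covers all our applications. Section~\ref{sec:framework} states a key lemma for this problem and derives Theorems~\ref{thm:main} and~\ref{thm:fast} and Corollary~\ref{cor:more}. The key lemma is proved in two parts: Section~\ref{sec:search} analyzes the search, and Section~\ref{sec:advice} constructs the stored suffixes. Section~\ref{sec:oracle} proves Theorem~\ref{thm:oracle}.

\section{Preliminaries}\label{sec:pre}

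\subsection{Notation}

We write $[a,b]$ for $\{a,a+1,\dots,b\}$ and $\log$ for the binary logarithm. We assume $n,W\ge2$ and put $N=W+1$. Items heavier than $W$ are ignored. In expressions such as $m^{O(J)}$ and $N^{O(1/J)}$, the constant in the exponent is absolute.

\subsection{Layered Instances}

A \emph{layered instance} is a directed multigraph on $m\ge2$ vertices, divided into non-empty layers $0,1,\dots,h$. Every edge goes from one layer to the next. It has a weight in $[0,W]$ and an integer cost of at most $L$ bits, possibly negative. The edges leaving a vertex have distinct indices in $[0,D-1]$, where $D\ge2$. An \emph{edge query} takes a vertex and an index and returns the corresponding edge, if it exists.

For a path $x$, let $w(x)$ and $c(x)$ be its total weight and cost. We consider only paths with $w(x)\le W$, and we allow empty paths. A path \emph{extends} each of its prefixes, including itself. The \emph{key} of a path is the pair formed by its last vertex and its weight. There are $mN$ possible keys.

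Let $\opt(a,b,r)$ be the least cost of a path from $a$ to $b$ of weight exactly $r$, or $\infty$ if there is none. A path that attains this value is \emph{optimal}. Every prefix of an optimal path is optimal, since otherwise we could replace it by a cheaper prefix with the same key.

To break ties, we change the cost $c$ of an edge with index $k$ that leaves layer $j$ to $cD^h+kD^j$. Along any path, the added terms sum to less than $D^h$. Dividing the new cost of a path by $D^h$ therefore gives its original cost as the quotient and its edge indices as the digits of the remainder. From now on, distinct paths with the same end points have distinct costs. A path from a known vertex is represented by its key and its cost.

A \emph{word} has $O(L+m\log(ND))$ bits, so a path occupies $O(1)$ words. An \emph{operation} is an arithmetic operation on words, a memory access, or an edge query.

The \emph{item graph} of a Knapsack instance is the layered instance with one vertex per layer, $m=n+1$ and $D=2$. Item $i$ gives two edges from layer $i-1$ to layer $i$. One has weight and cost zero. The other has the weight of the item, and its cost is the negated profit.

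\section{Framework for Proving the Main Theorems}\label{sec:framework}

The following lemma is our main technical result.

\begin{lemma}\label{lem:key}
Let $J\ge1$ and $K\in[1,N]$ be integers, and let
\[
B=\bigl\lceil 2mK(mN)^{1/J}\bigr\rceil .
\]
Given a layered instance and a vertex $s$, we can produce a stream of paths from $s$ that includes every optimal path from $s$, using
\[
m^{O(J)}\,(B+N/K)\log(ND)
\]
words of space. This can be done
\begin{enumerate}[label={\normalfont(\roman*)}]
\item deterministically, with $(mND)^{O(J)}$ operations, or
\item with zero error and an expected number of $m^{O(J)}(BD)^{J+O(1)}$ operations.
\end{enumerate}
\end{lemma}

The stream is never stored. Keeping a running minimum over it gives any desired value $\opt(s,b,r)$ and the corresponding path.

For Theorem~\ref{thm:main} we cannot apply the lemma to the item graph, because the space would have a polynomial factor in $n$. We apply it to a small graph whose edges are computed recursively.

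\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J=\Theta(1/\eta)$ be sufficiently large, and let $k=\lceil N^{1/J^2}\rceil\ge2$. For an interval $I$ of items and $r\in[0,W]$, let $\Best(I,r)$ be the largest profit of a subset of $I$ of weight exactly $r$, or $-\infty$ if there is none.

If $|I|\le1$, this value is immediate. Otherwise, split $I$ into $k$ consecutive blocks $I_1,\dots,I_k$, each with at most $\lceil|I|/k\rceil$ items. Form a layered instance with one vertex per layer, $m=k+1$ and $D=N$. For every $r'$ with $\Best(I_j,r')$ finite, there is an edge from layer $j-1$ to layer $j$ with index $r'$, weight $r'$ and cost $-\Best(I_j,r')$. An optimal path of weight $r$ from the first vertex to the last gives $\Best(I,r)$. We find it by Lemma~\ref{lem:key}(i) with $K=\lceil\sqrt N\rceil$, answering every edge query by a recursive call.

The recursion has depth at most $d=\lceil\log_k n\rceil$. We have $d\le\lceil\log n\rceil$ and $d\le1+J^2\log n/\log N$. Since $m\le N+1$, one invocation performs $N^{O(J)}$ operations, counting each recursive call as one. The total number of operations is thus
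\[
N^{O(Jd)}=N^{O(J)}n^{O(J^3)} .
\]
A word has $O(L+\log n+m\log N)$ bits, so the time bound follows.

For the space, note that $m\le3N^{1/J^2}$ and $B=O(m^2N^{1/2+1/J})$. One invocation therefore uses $O(N^{1/2+O(1/J)}(L+\log n))$ bits. At most $O(\log n)$ invocations are active at once, which gives the stated bound.

Finally, let $I$ consist of all items and choose $r$ to maximize $\Best(I,r)$. The optimal path tells us the weight used in each block. Descending into the blocks one after another outputs an optimal set within the same bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $J=\Theta(1/\delta)$ be sufficiently large, and let $\beta=1/(2J^2)$. If $n>N^{1/J^4}$, then $N<n^{J^4}$. In this case Theorem~\ref{thm:main} with $\eta=1/4$ takes time $n^{O(1)}L^{O(1)}$ and meets the space bound.

Otherwise, apply Lemma~\ref{lem:key}(ii) to the item graph with $K=\lceil N^{1/J^2}\rceil$. Output the cheapest path in the stream that ends at the last vertex. We have
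\begin{equation}\label{eq:B}
B\le m^{O(1)}N^{1/J+1/J^2}.
\end{equation}
So the expected number of operations is $m^{O(J)}N^{1+O(1/J)}$, and the number of words is at most $m^{O(J)}N^{1-1/J^2}\log N$. Since $m^{O(J)}=O(N^{O(1/J^3)})$, both bounds follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:more}]
For (i), take $n$ copies of the vertex set as layers. Between consecutive layers, put a copy of every edge, and join the two copies of each vertex by an edge of weight and cost zero. Apply Lemma~\ref{lem:key}(i) with $m=n^2$, $K=\lceil\sqrt N\rceil$ and $J=\lceil2/\eta\rceil$. This yields a cheapest walk of weight at most $W$. Removing its cycles increases neither weight nor cost.

For (ii), we use the standard rounding of profits~\cite{IK75}. Let $p$ be the largest profit of an item that fits, so that $p\le\mathrm{OPT}\le np$. We may assume $p>0$. For each $g=2^ip$ with $i\in[0,\lceil\log n\rceil]$, round the profits down to whole units of $\varepsilon g/(2n)$. Exchange the roles of weight and profit: the number of units becomes the weight, with capacity $\lceil2n/\varepsilon\rceil$, and the negated true weight becomes the profit. The procedure for $\Best$ allows negative profits, so it finds the least true weight for every number of units. Return the feasible solution with the largest rounded profit over all $g$. Some $g$ satisfies $\mathrm{OPT}\le g<2\,\mathrm{OPT}$. For this $g$, an optimal solution has at most $2n/\varepsilon$ units and loses at most $\varepsilon g/2\le\varepsilon\,\mathrm{OPT}$ by rounding.
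\end{proof}

\section{The Search}\label{sec:search}

Fix a layered instance, a vertex $s$, and the parameters $J,K,B$ of Lemma~\ref{lem:key}. Unless stated otherwise, paths in this section start at $s$.

\subsection{Filters}

\begin{definition}\label{def:filter}
A \emph{filter} is a pair $(U,R)$, where $R\subseteq[0,W]$ and $U$ is a set of paths that end in a common layer and have distinct keys. For a key $\kappa=(b,v)$ and a path $u\in U$ ending at $a$, let
\[
\score_\kappa(u)=c(u)+\opt(a,b,v-w(u)).
\]
The filter \emph{rejects} a path $x$ with key $\kappa$ if some $u\in U$ satisfies
\[
v-w(u)\in R\qquad\text{and}\qquad\score_\kappa(u)<c(x).
\]
\end{definition}

The score of $u$ is the least cost of an extension of $u$ with key $\kappa$. Hence a filter never rejects an optimal path. For a fixed key, the finite scores are distinct, because they are costs of distinct paths from $s$ to $b$. To evaluate a filter we need $\opt(a,b,r)$ only for $r\in R$.

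\begin{definition}\label{def:good}
Suppose that at least $mK$ members of $U$ have a finite score for $\kappa=(b,v)$. The $mK$ members with the smallest scores are the \emph{leaders} for $\kappa$, and the set
\[
Y(U,\kappa)=\{v-w(u): u\text{ is a leader for }\kappa\}
\]
is a \emph{demand} of $U$. The filter $(U,R)$ is \emph{good} if $R$ meets every demand of $U$.
\end{definition}

At most $m$ members of $U$ have the same weight. So every demand is a subset of $[0,W]$ with at least $K$ elements.

\begin{lemma}\label{lem:filter}
Let $(U,R)$ be a good filter and let $\kappa$ be a key. At most $mK$ members of $U$ have an extension with key $\kappa$ that the filter does not reject.
\end{lemma}

\begin{proof}
Only members with a finite score have an extension with key $\kappa=(b,v)$, so we may assume that there are at least $mK$ of them. Since the filter is good, some leader $u^*$ has $v-w(u^*)\in R$. Let $x$ have key $\kappa$ and extend a member $u$ that is not a leader. Then
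\[
c(x)\ge\score_\kappa(u)>\score_\kappa(u^*),
\]
so $x$ is rejected.
\end{proof}

\subsection{The Algorithm}

For a set $H$ of paths ending in one layer, let $\Ext(H)$ be the result of one step of Bellman's algorithm. That is, extend every path of $H$ by one edge in all possible ways, discard the extensions heavier than $W$, and keep the cheapest one for each key.

An \emph{address} is a non-empty sequence of at most $J$ layer numbers. There are at most $2m^J$ addresses. The search is given \emph{advice}, which consists of the following for every address $\tau$:
\begin{itemize}
\item a sorted set $R_\tau\subseteq[0,W]$;
\item a table of the values $\opt(a,b,r)$, for all $r\in R_\tau$, all vertices $b$, and all vertices $a$ in the layer named by the last entry of $\tau$.
\end{itemize}
Section~\ref{sec:advice} explains how to compute the advice, and why each address has its own set.

The search is Algorithm~\ref{alg:explore}. The \emph{run from $s$} is the call in which $\ell=J$, the path $p$ is the empty path at $s$, and $F$ and $\sigma$ are empty. An iteration of the loop is a \emph{round}. The \emph{address of the round} is its value of $\tau$, and the \emph{filter of the round} is $(U,R_\tau)$.

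\begin{algorithm}[ht]
\caption{\texttt{Explore}$(\ell,p,F,\sigma)$}\label{alg:explore}
\begin{algorithmic}[1]
\Statex \textbf{Input:} a level $\ell$, a path $p$, a list $F$ of filters, and a sequence $\sigma$ of $J-\ell$ layer numbers
\Statex \textbf{Output:} a stream of paths, followed by \done{} or \overflow{}
\State Emit $p$
\If{$\ell=0$}
  \State \Return \done{} if some filter in $F$ rejects $p$, and \overflow{} otherwise
\EndIf
\State $U:=\{p\}$, and let $j_0$ be the layer in which $p$ ends
\For{$j:=j_0,\dots,h$}
  \State Let $\tau$ be $\sigma$ followed by $j$, and let $F'$ be $F$ followed by $(U,R_\tau)$
  \State Call \texttt{Explore}$(\ell-1,u,F',\tau)$ for every $u\in U$\label{line:calls}
  \State $H:=\{u\in U:\text{the call for $u$ returned \overflow{}}\}$
  \If{$|H|>B$}
    \State \Return \overflow{}
  \EndIf
  \State $U:=\Ext(H)$
\EndFor
\State \Return \done{}
\end{algorithmic}
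\end{algorithm}

Paths emitted by recursive calls belong to the stream, whatever those calls return. In line~\ref{line:calls}, all the calls are made even if more than $B$ of them have already overflowed.

We first bound the resources of a run. These bounds hold for any choice of the sets $R_\tau$.

\begin{lemma}\label{lem:cost}
A run has at most $(mBD)^d$ calls at depth $d$, and at most $(mBD)^J$ rounds in total. It takes $m^{O(J)}(BD)^{J+O(1)}$ operations and uses $O(JB)$ words in addition to the advice.
\end{lemma}

\begin{proof}
A call has at most $m$ rounds, and $|U|\le BD$ in each of them. This bounds the number of calls. Only calls at depths $0,\dots,J-1$ have rounds, so there are at most $2m(mBD)^{J-1}\le(mBD)^J$ rounds.

We do not store $U$, since $D$ may be large. After the first round of a call, we keep the set $H$ of the preceding round. To list $U=\Ext(H)$, we go through the at most $BD$ extensions and compare each with all the others. This takes $O((BD)^2)$ operations and $O(1)$ further words. Of the new set $H$ we store at most $B+1$ members. Filters and addresses are read from the active calls. Hence each of the at most $J+1$ active calls needs $O(B)$ words.

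A call at level $0$ tests $J$ filters. For each filter it lists $U$ and performs one binary search in the advice per member. A binary search takes $O(\log N)$ operations, and $\log N\le J\log B$. Multiplying by the number of calls gives the bound on operations.
\end{proof}

The next two lemmas describe the two possible outcomes of a call.

\begin{lemma}\label{lem:done}
If \texttt{Explore}$(\ell,p,F,\sigma)$ returns \done{}, then it has emitted every optimal path that extends $p$.
\end{lemma}

\begin{proof}
We use induction on $\ell$. If $\ell=0$, then $p$ is rejected. So $p$ is not optimal, and no optimal path extends it.

Let $\ell\ge1$, and let $x$ be an optimal path extending $p$. In the first round, $U$ contains a prefix of $x$. Consider any round in which $U$ contains a prefix $u$ of $x$. If $u=x$, then the call for $u$ emits $x$. If the call for $u$ returns \done{}, then it emits $x$ by induction. In the remaining case, $u\in H$ and $u\ne x$. The prefix of $x$ with one more edge is then optimal, so it is the unique cheapest path with its key and belongs to $\Ext(H)$. Since the present call does not overflow, this prefix is in $U$ in the next round. The remaining case can occur only finitely often, so $x$ is emitted.
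\end{proof}

\begin{lemma}\label{lem:overflow}
Suppose that the filter of every round of the run is good, and let $g=B/(mK)$. If a call \texttt{Explore}$(\ell,p,F,\sigma)$ of the run returns \overflow{}, then the extensions of $p$ that no filter in $F$ rejects have at least $g^\ell$ distinct keys.
\end{lemma}

\begin{proof}
We use induction on $\ell$. If $\ell=0$, then $p$ itself is not rejected and supplies one key.

Let $\ell\ge1$, and consider the round in which $|H|>B$. For $u\in H$, let $Q_u$ be the set of keys of those extensions of $u$ that no filter in $F'$ rejects. By induction, $|Q_u|\ge g^{\ell-1}$. The list $F'$ contains the good filter $(U,R_\tau)$, and $H\subseteq U$. By Lemma~\ref{lem:filter}, every key lies in at most $mK$ of the sets $Q_u$. Therefore
\[
\Bigl|\bigcup_{u\in H}Q_u\Bigr|\ \ge\ \frac{|H|\,g^{\ell-1}}{mK}\ \ge\ g^\ell .
\]
Every key in this union belongs to an extension of $p$ that no filter in $F$ rejects.
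\end{proof}

We call the advice \emph{good} if the filter of every round is good, and \emph{valid} if the run returns \done{}.

\begin{corollary}\label{cor:valid}
Good advice is valid. With valid advice, the run from $s$ emits every optimal path from $s$.
\end{corollary}

\begin{proof}
We have $g^J\ge2^JmN$, while there are only $mN$ keys. By Lemma~\ref{lem:overflow}, a run with good advice cannot overflow. The second statement is Lemma~\ref{lem:done} for the empty path.
\end{proof}

\section{Constructing the Advice}\label{sec:advice}

The sets $R_\tau$ must meet the demands of the run, but the run itself depends on these sets. We first show that this dependence has no cycle.

\subsection{Ordering the Choices}

Order the addresses lexicographically, with every address preceding its proper extensions. A \emph{demand at $\tau$} is a demand of the set $U$ in some round with address $\tau$. We count demands with multiplicity, once for each round and key.

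\begin{lemma}\label{lem:order}
The demands at $\tau$ are determined by the sets $R_{\tau'}$ with $\tau'<\tau$.
\end{lemma}

\begin{proof}
Every table in the advice is determined by its set, and the demands of $U$ depend only on $U$ and the instance. It therefore suffices to show that the sets $R_{\tau'}$ with $\tau'<\tau$ determine which rounds with address $\tau$ occur, and the values of $F$ and $U$ at their start. We use induction along the order.

Write $\tau=\sigma j$. A round with address $\tau$ belongs to a call whose last argument is $\sigma$. If $\sigma$ is empty, this is the top call, whose arguments are fixed. Otherwise these calls are made in the rounds with address $\sigma<\tau$. There is one for each member of $U$, regardless of the outcomes of the others. By induction, their arguments are determined by the sets $R_{\tau'}$ with $\tau'\le\sigma$.

Before its round $j$, such a call and its recursive calls consult $R_{\tau'}$ only if $\tau'$ is a prefix of $\sigma$ or begins with $\sigma j'$ for some $j'<j$. All these addresses precede $\tau$. Their sets thus determine whether the call reaches round $j$, and its set $U$ in that round.
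\end{proof}

By Lemma~\ref{lem:cost}, every run has at most
\[
Z=mN(mBD)^J
\]
demands in total. We will choose each $R_\tau$ of size at most
\[
M=\bigl\lceil(N/K)\ln(2Z)\bigr\rceil,\qquad\text{so that}\qquad(1-K/N)^M\le\frac1{2Z}.
\]

We compute advice for all start vertices, in decreasing order of their layers, and keep all of it. When we come to $s$, every vertex $a$ in a later layer has valid advice. By Corollary~\ref{cor:valid}, one run from $a$ then yields any collection of values $\opt(a,b,r)$ that we have room to store. This run reads only the stored advice for $a$ and starts no other run.

No values are needed for vertices in the layer of $s$. Indeed, if $\tau$ ends with that layer, then in every round with address $\tau$ the set $U$ consists of the empty path. It has no demand, since $1<mK$. Addresses that end with an earlier layer never occur. For all these addresses we put $R_\tau=\emptyset$. It remains to choose the other sets.

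\subsection{A Randomized Construction}

\begin{lemma}\label{lem:random}
Given valid advice for all vertices in later layers, we can find valid advice for $s$ with an expected number of $m^{O(J)}(BD)^{J+O(1)}$ operations.
\end{lemma}

\begin{proof}
Form each remaining $R_\tau$ from $M$ independent uniform samples of $[0,W]$. Fix $\tau$ and condition on the sets with earlier addresses. By Lemma~\ref{lem:order}, this fixes the demands at $\tau$. Each has at least $K$ elements, so $R_\tau$ misses it with probability at most $1/(2Z)$. Summing over $\tau$, the expected number of missed demands is at most the expected number of demands divided by $2Z$, which is at most $1/2$. Hence the advice is good with probability at least $1/2$.

Fill the tables by one run from each vertex in a later layer. Then perform the run from $s$, ignoring its stream. If it overflows, discard the advice for $s$ and start again. By Corollary~\ref{cor:valid}, the expected number of attempts is at most two.

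An attempt makes at most $m$ runs, and looks up each emitted path in at most $2m^J$ sorted sets. Sampling and sorting the sets and initializing the tables take $m^{O(J)}N\log^{O(1)}(ND)$ operations. Since $N\le B^J$, the bound follows from Lemma~\ref{lem:cost}.
\end{proof}

\subsection{A Deterministic Construction}

\begin{lemma}\label{lem:greedy}
Given valid advice for all vertices in later layers, we can find good advice for $s$ deterministically with $(mND)^{O(J)}$ operations.
\end{lemma}

\begin{proof}
Treat the addresses in increasing order. When we reach $\tau$, the demands at $\tau$ are fixed by Lemma~\ref{lem:order}, and no later choice changes them. Starting with $R_\tau=\emptyset$, repeatedly add a weight that lies in the largest number of demands at $\tau$ not yet met. By averaging, it lies in at least a $K/N$ fraction of them. After $M$ steps at most $Z(1-K/N)^M<1$ demands remain. So all demands are met after at most $M$ steps, and we then fill the table for $\tau$ using runs from later vertices.

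To carry out a step, we count for each candidate weight in turn the unmet demands that contain it. For this, perform the run from $s$ with the sets at $\tau$ and all later addresses taken to be empty. By Lemma~\ref{lem:order}, this run has the correct demands at $\tau$. Pause at each round with address $\tau$ and go through all keys. A score can be computed by one run from a vertex in a later layer. So we can count the finite scores, and we can decide whether a member of $U$ is a leader by counting the smaller scores. Going through the leaders tells us whether the demand contains the candidate and whether it meets the current $R_\tau$. Neither the demands nor the lists of scores are stored.

At most two runs are active at once. Since $B=O(m^2N^2)$, every loop above has $(mND)^{O(J)}$ iterations and every run takes $(mND)^{O(J)}$ operations. The loops and runs are nested to constant depth, which gives the bound.
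\end{proof}

\subsection{Putting Things Together}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Compute valid advice for all vertices, from the last layer to the first. Use Lemma~\ref{lem:greedy} for (i) and Lemma~\ref{lem:random} for (ii). Then perform the run from $s$. By Corollary~\ref{cor:valid}, its stream contains every optimal path from $s$. The bounds on operations follow from these two lemmas and Lemma~\ref{lem:cost}.

There are $m$ start vertices, each with at most $2m^J$ addresses. The set and table of one address occupy $O(m^2M)$ words, and $M=O((N/K)\,J\log(mND))$. Apart from the advice, we keep at most two runs and a constant number of counters of $O(J)$ words each. These need $O(JB)$ words. The total is $m^{O(J)}(B+N/K)\log(ND)$ words.
\end{proof}

\section{A Data Structure for All Targets}\label{sec:oracle}

We use the following result; see also the formulation in~\cite{GGH20}.

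\begin{theorem}[Fiat and Naor~\cite{FN99}]\label{thm:FN}
Let $f$ map a set of size $X$ to itself, and let $S,T\le X$ satisfy $S^3T\ge X^3$. There is a data structure of $S\log^{O(1)}X$ bits that finds a preimage of any point in the image of $f$, using $T\log^{O(1)}X$ time and evaluations of $f$. Given the values of $f$, it can be built with high probability in time polynomial in $X$.
\end{theorem}

The plan is to give a short name to every call at level $0$, and to invert the map from names to weights.

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Let $J=\Theta(1/\delta)$ be sufficiently large, and let $\beta=1/(2J^2)$. If $n>N^{1/J^4}$, then Bellman's table has $n^{O(1)}$ entries and we store it. So assume $n\le N^{1/J^4}$.

Take the item graph, its first vertex $s$, and $K=\lceil N^{1/J^2}\rceil$. Compute good advice using Lemma~\ref{lem:greedy}. In the rest of the proof, $A\lesssim A'$ means $A\le A'\cdot m^{O(J)}\log^{O(1)}N$.

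\paragraph{Naming the optimal paths.}
A \emph{leaf} is a call at level $0$ in the run from $s$. It is identified by $J$ pairs, each giving a round and a position in that round's set $U$. Since $D=2$, we can encode these pairs as a \emph{name} in $[0,P-1]$, where by~\eqref{eq:B}
\[
P=(2mB)^J\lesssim N^{1+1/J}.
\]
A leaf is \emph{useful} if its path ends at the last vertex and none of its filters rejects that path.

Every optimal path to the last vertex is the path of a useful leaf. Indeed, some call emits it by Corollary~\ref{cor:valid}. That call passes it down to level $0$ through first rounds, and no filter rejects it.

For any weight $r$, the number of useful leaves of weight $r$ is at most
\[
\mu=(m^2K)^J\lesssim N^{1/J}.
\]
To see this, note that a call has at most $m$ rounds. By Lemma~\ref{lem:filter}, at most $mK$ of the calls made in one round lead to such a leaf.

\paragraph{Decoding a name.}
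Store the items, the advice for $s$, and the set $U$ of every round of every call with $\ell\ge3$. Each stored path corresponds to a call at one of the depths $1,\dots,J-2$. By Lemma~\ref{lem:cost} and~\eqref{eq:B}, their number is at most
\[
2(2mB)^{J-2}\lesssim N^{1-1/J}.
\]
The advice occupies $\lesssim N^{1-1/J^2}$ words.

Given a name, follow its first $J-2$ pairs through the stored sets. This gives the arguments of a call at level $2$, including its filters, or shows that the name is unused. Repeating that call takes $\lesssim N^{O(1/J)}$ operations. It tells us whether the name belongs to a useful leaf and, if so, gives the path of that leaf.

\paragraph{Finding the right name.}
Let $\mathcal Q$ consist of the first $\lceil\mu\log P\rceil$ primes. Both $|\mathcal Q|$ and $\max\mathcal Q$ are $\lesssim N^{1/J}$. For $q\in\mathcal Q$, define
\[
f_q(z)=\begin{cases}(r,\ z\bmod q)&\text{if $z$ names a useful leaf of weight $r$,}\\ \bot&\text{otherwise.}\end{cases}
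\]
After padding the domain with points mapped to $\bot$, we may regard each $f_q$ as a map from a set of size $X$ to itself, where $N\le X\lesssim N^{1+1/J}$. Apply Theorem~\ref{thm:FN} to each $f_q$ with $S=\lceil X/N^{3/J}\rceil$ and $T=\lceil N^{9/J}\rceil$. Together, these structures occupy $\lesssim N^{1-1/J}$ bits.

To answer a query $r$, try to invert $f_q$ at $(r,y)$ for every $q\in\mathcal Q$ and every $y\in[0,q-1]$, stopping each attempt at its time bound. Decode the returned names and keep the useful leaves of weight $r$. Return the profit of the cheapest one. If there is none, report that no set has weight $r$. This takes $\lesssim N^{O(1/J)}$ operations.

Every path that we keep is a solution of weight $r$. Conversely, suppose that a solution of weight $r$ exists, and let $z^*$ name a useful leaf whose path is the optimal one. There are fewer than $\mu$ other useful leaves of weight $r$. For the name $z$ of any of them, $z-z^*$ has at most $\log P$ prime divisors. So some $q\in\mathcal Q$ divides none of these differences. For this $q$, the only preimage of $(r,z^*\bmod q)$ is $z^*$, and the query finds it.

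Finally, $m^{O(J)}=O(N^{O(1/J^3)})$. The structure therefore has $O(N^{1-\beta}L)$ bits, and a query takes time $O(N^{\delta})\cdot\poly(L,\log n)$. Every step of the construction takes $\poly(n,W,L)$ time.
\end{proof}

\section{Conclusion}

Knapsack with arbitrary profits can be solved in pseudo-polynomial time with little more than the square root of the space that Bellman's table takes. When there are few items, a polynomial saving remains possible in almost linear time, and also when all targets must be answered quickly.

We have not settled whether Knapsack admits $\poly(n,W,L)$ time and $\poly(n,\log W,L)$ space. The exponent $1/2$ is the limit of our analysis: it stores $W/K$ suffixes, and it makes progress only when it also stores more than $K$ prefixes. A natural next step is to reach space $W^{1/2-\Omega(1)}$ in pseudo-polynomial time.

\end{document}
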